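\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\inl}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1: #2.}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Uniform Decay in a Steady Planar Flow]{Diffusivity independent decay of passive scalars in a steady planar flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B40; Secondary 35Q35, 76F25, 76R05}
\keywords{Anomalous dissipation, steady flow, Peano curve}

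\begin{abstract}
We ask whether a time independent incompressible flow on the two dimensional torus can drive every passive scalar to equilibrium at a rate that does not depend on the diffusivity.
Such a rate was previously obtained for time dependent flows.
For every $\alpha<1$ we construct a steady $C^\alpha$ flow in which all mean zero $H^1$ data decay like a negative power of time, uniformly over all diffusivities.
We also show that uniform decay of all data can occur precisely when the mean velocity has irrational slope, and that no bounded steady planar flow achieves a rate faster than $1/t$.
The stream function is modelled on the Peano curve, and the proof compares the scalar in a hierarchy of channels with its averages over cells of diffusive size.
\end{abstract}

\maketitle

\section{Introduction}

A dye stirred by a smooth incompressible flow relaxes more and more slowly as its diffusivity tends to zero.
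Rough flows can behave differently: they may carry the dye to arbitrarily small scales in finite time, so that a fixed amount of variance is lost however weak the diffusion is.
This is known as \emph{anomalous dissipation}.
It has been proved for several time dependent flows~\cite{DEIJ22,CCS23,EL24,AV25}, and Hess-Childs and Rowan~\cite{HCR25} found one that dissipates \emph{all} of the variance of \emph{every} initial datum.

Steady flows in two dimensions are much more constrained, because trajectories are confined to level sets of the stream function.
Johansson and Sorella~\cite{JS24} showed that anomalous dissipation is nevertheless possible for such flows.
Their result concerns a particular datum, which loses some variance along a sequence of diffusivities.

In this paper we determine when a steady planar flow can dissipate all data completely, uniformly in the diffusivity.
The answer depends only on the arithmetic of the mean velocity.
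When its slope is Diophantine we obtain an algebraic decay rate, and we show that an algebraic rate is the most one can have.

\section{Main Result}

Let $u$ be a bounded, divergence free, time independent vector field on $\T^2=\R^2/\Z^2$, and let $\theta(t)=P^\ka_t\theta_0$ solve
\begin{equation}\label{e:ad}
\partial_t\theta+u\cdot\nabla\theta-\ka\Delta\theta=0\,,\qquad \theta(0)=\theta_0\,.
\end{equation}
The operators $P^\ka_t$ preserve the mean, are contractions on every $L^p$, and satisfy
\begin{equation}\label{e:energy}
\norm{\theta(t)}_{L^2}^2+2\ka\int_0^t\norm{\nabla\theta}_{L^2}^2\,d\tau=\norm{\theta_0}_{L^2}^2\,.
\end{equation}
By the Poincar\'e inequality, mean zero solutions decay at least like $e^{-4\pi^2\ka t}$.
We are interested in decay that survives the limit $\ka\to0$.

We call $b\in\R^2$ \emph{irrational} if $b\cdot k\neq0$ for all $k\in\Z^2\setminus\{0\}$.
We call it \emph{Diophantine} if $\abs{b\cdot k}\geq c\abs{k}^{-\nu}$ for some $c,\nu>0$ and all such $k$.

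\begin{theorem}\label{t:main}
Let $\alpha\in(0,1)$ and let $b\in\R^2$ be irrational.
There is a time independent, divergence free $u\in C^\alpha(\T^2;\R^2)$ with mean $b$ such that
\begin{equation}\label{e:qual}
\lim_{t\to\infty}\ \sup_{\ka>0}\,\norm{P^\ka_t\theta_0}_{L^2}=0
\qquad\text{for every mean zero }\theta_0\in L^2(\T^2)\,.
\end{equation}
If $b$ is Diophantine, there are in addition constants $a>0$ and $C<\infty$ such that
\begin{equation}\label{e:rate}
\norm{P^\ka_t\theta_0}_{L^2}\leq \frac{C}{t^a}\,\norm{\theta_0}_{H^1}
\end{equation}
for all $t>0$, all $\ka>0$ and all mean zero $\theta_0\in H^1(\T^2)$.
\end{theorem}

By~\eqref{e:energy}, the variance dissipated up to time $t$ tends to the entire initial variance as $t\to\infty$, uniformly in $\ka$.
No subsequence of diffusivities is taken, and no datum is excluded.
In particular the theorem applies to data that are steady states of the transport equation, of which our flow has many.

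The assumption on $b$ and the form of the rate are both forced.
Throughout we write $\norm{\cdot}_\Lip$ for the $W^{1,\infty}$ norm.

\begin{proposition}\label{p:lower}
Let $u$ be any bounded, divergence free, time independent vector field on $\T^2$, and let $b$ be its mean.
\begin{enumerate}
\item If $b$ is not irrational, there is a nonzero, mean zero, Lipschitz $\theta_0$ such that $P^\ka_t\theta_0\to\theta_0$ in $L^2$ as $\ka\to0$, for every $t$.
\item There is $c>0$ such that for every $t\geq1$ some mean zero $\theta_0$ with $\norm{\theta_0}_\Lip\leq1$ satisfies $\liminf_{\ka\to0}\norm{P^\ka_t\theta_0}_{L^2}\geq c/t$.
\end{enumerate}
\end{proposition}

Thus a vector is the mean of a bounded steady planar flow satisfying~\eqref{e:qual} if and only if it is irrational, and the exponent in~\eqref{e:rate} can never exceed $1$.
We do not determine the best exponent.
The one produced by our proof is small, and tends to $0$ as $\alpha\to1$.

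We now compare these results with earlier work.
Repeating the flow of~\cite{HCR25} periodically in time gives exponential decay at a rate independent of $\ka$.
Proposition~\ref{p:lower} shows that this has no steady analogue in two dimensions.
The closest result for steady flows is~\cite[Theorem~1.1]{JS24}, which provides a $C^\alpha$ field and one smooth datum for which $\limsup_{\ka\to0}\ka\int_0^1\norm{\nabla\theta}_{L^2}^2\,dt>0$.
The authors of~\cite{JS24} also observe that a periodic stream function is itself a datum that is never dissipated.
This is the case $b=0$ of the first part of Proposition~\ref{p:lower}, and is an instance of the $H^1$ eigenfunction obstruction of~\cite{CKRZ08}.
Theorem~\ref{t:main} shows that once a mean flow is allowed, nothing else prevents complete dissipation.
The second part of Proposition~\ref{p:lower} is related to the $\ka^{1/3}$ bound on enhanced dissipation rates in~\cite{BCZM22}.

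Flows as in Theorem~\ref{t:main} are necessarily special.
By~\cite{ABC14,Row24}, anomalous dissipation requires the stream function to violate the weak Sard property, so that $u$ vanishes on a set of positive area.
This fails almost surely for nondegenerate random fields~\cite{BBDM26}, and even when it holds it need not produce any dissipation~\cite{Pap26}.

\subsection{The main idea behind the proof.}

The following description is only heuristic.
Our flow vanishes on a Cantor set $E$ of positive area.
One tree of channels carries fluid into $E$, and a second tree carries it out.
The use of a fat Cantor set fed by branching channels comes from~\cite{JS24}, and goes back to the Sard type counterexamples of~\cite{Whi35,ABC13}.
We arrange the channels in the pattern of Peano's curve~\cite{Pea90}, with neighbouring cells mirror images of each other.
This leaves no closed stream lines and no stagnant open sets, and the ratio of successive scales stays bounded.

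A cell of diameter $\ell$ carries a flux of order $\ell^2$.
Hence, for \emph{every} small $\ka$, there is a generation of cells with $\ell\approx\sqrt\ka$ and P\'eclet number of order one.
A particle that reaches such a cell is mixed within it, and stays there for a random time of order one.
These delays damp all oscillations in time, so the solution becomes nearly steady.

It remains to see that a nearly steady state is nearly constant.
The transport equation alone does not give this, since any function supported on $E$ is steady.
However, diffusion in the cells of size $\sqrt\ka$ ties the values on $E$ to the values in both trees.
A nearly steady state is therefore close to a function of the stream function, and an irrational mean flow forces this function to be almost constant.

\subsection*{Plan of this paper}
Section~\ref{s:main} reduces Theorem~\ref{t:main} to two lemmas, and Section~\ref{s:lower} proves Proposition~\ref{p:lower}.
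In Section~\ref{s:flow} we construct the flow.
Section~\ref{s:cells} contains the estimates on cells of diffusive size, including the proof of the first lemma.
The second lemma is proved in Section~\ref{s:steady}.

\section{Proof of the Decay Estimate (Theorem~\ref{t:main})}\label{s:main}

It is convenient to work on the torus $\T=\R^2/(2\Z)^2$, with
\[
b=\tfrac12(1,-\gamma)\,,\qquad \gamma>1\text{ irrational}\,.
\]
The general case follows by reflecting and exchanging coordinates, dilating space, and multiplying $u$ by a constant.
These operations only change $t$ and $\ka$ by constant factors.
From now on $c$ and $C$ denote positive constants that depend only on $\alpha$ and $\gamma$, except in Section~\ref{s:lower}.

In Section~\ref{s:flow} we construct a divergence free $u\in C^\alpha(\T;\R^2)$ with mean $b$, and a compact set $E$ of positive area, for which the next two lemmas hold.
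The first says that time increments on $E$ are controlled by the total dissipation.

\begin{lemma}[Increments on $E$]\label{l:trap}
If $\ka\leq1$ and $\theta$ solves~\eqref{e:ad} with smooth initial data, then for every $\tau\geq0$,
\[
\int_0^\infty\norm{\theta(t+\tau)-\theta(t)}_{L^2(E)}^2\,dt\leq C(1+\tau)^2\norm{\theta_0}_{L^2}^2\,.
\]
\end{lemma}

The second says that nearly steady states are weakly close to constants.
We write $f_E$ for the average of $f$ over $E$.

\begin{lemma}[Nearly steady states]\label{l:steady}
There is a nondecreasing function $\lambda$, with $\lambda(\eta)\to0$ as $\eta\to0$, with the following property.
Suppose $0<\ka\leq\eta$, and $f\in C^2(\T)$ satisfies
\begin{equation}\label{e:almost}
\norm{f}_{L^\infty}\leq1\,,\qquad \norm{\ka\Delta f\pm u\cdot\nabla f}_{L^1}\leq\eta
\end{equation}
for one choice of the sign.
Then for every Lipschitz function $\varphi$ on $\T$,
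\[
\Bigl|\int_\T(f-f_E)\,\varphi\Bigr|\leq\lambda(\eta)\norm{\varphi}_\Lip\,.
\]
If $b$ is Diophantine, we may take $\lambda(\eta)=C\eta^c$.
\end{lemma}

Given these, we split the solution into a time average and a remainder.
This splitting is familiar from the mean ergodic theorem and the theorem of Katznelson and Tzafriri~\cite{KT86}.
Here both parts are estimated directly.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $P_t=P^\ka_t$ and $L=\ka\Delta-u\cdot\nabla$.
Suppose first that $\theta_0$ is smooth and has mean zero, that $\norm{\theta_0}_\Lip\leq1$, and that $t\geq1$ and $\ka\leq1/t$.
By the Schauder estimates all solutions below are classical.
Set
\[
M=t^{1/3}\,,\qquad \mathcal A=\frac1M\int_0^MP_\tau\,d\tau\,.
\]

\step1{The time average}
Let $f=\mathcal A^*\mathcal A\theta_0$.
Then $\abs f\leq1$ and $L^*f=M^{-1}(P_M^*-I)\mathcal A\theta_0$, so $\norm{L^*f}_{L^1}\leq8/M$.
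Since $\theta_0$ has mean zero, Lemma~\ref{l:steady} gives
\begin{equation}\label{e:avg}
\norm{\mathcal A\theta_0}_{L^2}^2=\int_\T(f-f_E)\,\theta_0\leq\lambda(8/M)\,.
\end{equation}

\step2{The remainder}
Let $g(\tau)=P_\tau(\theta_0-\mathcal A\theta_0)$, and note that $\abs g\leq2$.
The function $e=\frac1{4t}\int_0^tg^2\,d\tau$ takes values in $[0,1]$, and
\[
Le=\frac1{4t}\Bigl(g(t)^2-g(0)^2+2\ka\int_0^t\abs{\nabla g}^2\,d\tau\Bigr)\,.
\]
By the energy identity, $\norm{Le}_{L^1}\leq8/t$.
Next, $g(\tau)$ is the average of $\theta(\tau)-\theta(\tau+\tau')$ over $\tau'\in[0,M]$, so Lemma~\ref{l:trap} shows $e_E\leq CM^2/t$.
We now use that $\norm{g(\tau)}_{L^2}$ is nonincreasing, and apply Lemma~\ref{l:steady} with $\varphi=1$.
This yields
\begin{equation}\label{e:rem}
\norm{g(t)}_{L^2}^2\leq4\int_\T e\leq \frac{CM^2}{t}+4\lambda(8/t)\,.
\end{equation}
Since $P_t\theta_0=g(t)+P_t\mathcal A\theta_0$, the bounds~\eqref{e:avg} and~\eqref{e:rem} imply
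\[
\norm{P_t\theta_0}_{L^2}\leq\Lambda(t):=C\bigl(t^{-1/3}+\lambda(8t^{-1/3})\bigr)^{1/2}\,.
\]

\step3{General diffusivities and data}
Now let $t\geq1$ and $\ka>0$ be arbitrary.
If $\ka\leq t^{-1/2}$ we use the previous bound at time $\sqrt t$, and otherwise we use the Poincar\'e inequality.
For smooth mean zero $\theta_0$ this gives
\begin{equation}\label{e:liprate}
\sup_{\ka>0}\,\norm{P^\ka_t\theta_0}_{L^2}\leq\bigl(\Lambda(\sqrt t\,)+2e^{-\pi^2\sqrt t}\bigr)\norm{\theta_0}_\Lip\,.
\end{equation}
As $P_t^\ka$ is a contraction on $L^2$, \eqref{e:qual} follows by density.

If $b$ is Diophantine, the factor on the right of~\eqref{e:liprate} is at most $Ct^{-2a}$ for some $a>0$.
Mollifying $\theta_0\in H^1$ at scale $t^{-a}$ changes it by at most $Ct^{-a}\norm{\theta_0}_{H^1}$ in $L^2$, and produces a function with Lipschitz norm at most $Ct^a\norm{\theta_0}_{H^1}$.
This proves~\eqref{e:rate} for $t\geq1$, and for $t<1$ it is trivial.
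\end{proof}

\section{Obstructions to Decay (Proposition~\ref{p:lower})}\label{s:lower}

In this section $u$ is an arbitrary bounded divergence free field on $\T^2$, and constants may depend on $u$.
Write $u=(\partial_yH,-\partial_xH)$, where $H$ is Lipschitz on $\R^2$, the function $H(p)-\beta\cdot p$ is periodic, and $\beta=(-b_2,b_1)$.

\begin{proof}[Proof of Proposition~\ref{p:lower}]
For Lipschitz $g$, the difference $\phi=P^\ka_tg-g$ solves~\eqref{e:ad} with source $\ka\Delta g-u\cdot\nabla g$.
Testing with $\phi$ gives
$\frac{d}{dt}\norm{\phi}_{L^2}^2\leq\frac\ka2\norm{\nabla g}_{L^2}^2+2\norm{u\cdot\nabla g}_{L^2}\norm{\phi}_{L^2}$, and hence
\begin{equation}\label{e:stay}
\norm{P^\ka_tg-g}_{L^2}\leq\sqrt{\ka t}\,\norm{\nabla g}_{L^2}+t\norm{u\cdot\nabla g}_{L^2}\,.
\end{equation}

Suppose $b$ is not irrational.
If $b\neq0$ then $\beta\cdot\Z^2=h\Z$ for some $h>0$, and we take $g=\cos(2\pi H/h)$.
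If $b=0$ we take $g=H$, unless $u=0$, in which case any nonconstant smooth $g$ will do.
In each case $g$ is periodic and nonconstant, and $u\cdot\nabla g=0$.
After subtracting the mean of $g$, both assertions follow from~\eqref{e:stay}.

Now suppose $b$ is irrational.
By Dirichlet's theorem, for each positive integer $N$ there is $k\in\Z^2$ with $1\leq k_1\leq N$ and $\abs{k_2-k_1\beta_2/\beta_1}\leq1/N$.
Put $\xi=2\pi k_1/\beta_1$ and $v=2\pi k-\xi\beta$.
Then $\abs v\leq2\pi/N$, and $\abs\xi\to\infty$ as $N\to\infty$.
The function $g(p)=\exp(i\xi H(p)+iv\cdot p)$ is periodic, and
\[
\abs g=1\,,\qquad\abs{\nabla g}\leq CN\,,\qquad\abs{u\cdot\nabla g}\leq C/N\,.
\]
By the coarea formula, $H$ pushes the area on $[0,1]^2\cap\{\nabla H\neq0\}$ to an absolutely continuous measure.
The Riemann--Lebesgue lemma then gives
\[
\limsup_{N\to\infty}\Bigl|\int_{\T^2}g\Bigr|\leq\abs{\{u=0\}}<1\,.
\]
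So for large $N$, the real or the imaginary part of $g-\int g$ has $L^2$ norm at least some $c_0>0$.
We apply~\eqref{e:stay} to this part, with $N=\lceil C_1t\rceil$ and $C_1$ large.
At time $t$ its norm is at least $c_0/2-o(1)$ as $\ka\to0$.
Dividing by its Lipschitz norm, which is at most $Ct$, finishes the proof.
\end{proof}

\section{Construction of the Flow}\label{s:flow}

We will build a stream function $H$ on $\R^2$ and set $u=(\partial_yH,-\partial_xH)$.
Fix $\rho\in(0,1)$ with $\rho^2>3^{-(1-\alpha)/2}$, and let
\[
\ep_m=\tfrac14\rho^m\,,\qquad s(t)=3t^2-2t^3\,.
\]

\subsection{The stream function on the unit square}

For $m\geq0$, divide $[0,1]$ into five consecutive intervals $I^0_m,J^1_m,I^1_m,J^2_m,I^2_m$.
The $I^i_m$ are closed and have length $(1-2\ep_m)/3$, and the $J^i_m$ are open and have length $\ep_m$.
Let $T_m\colon[0,1]\to[0,1]$ be the continuous map that sends each $I^i_m$ affinely onto $[0,1]$, increasing for $i=0,2$ and decreasing for $i=1$, and is constant on each $J^i_m$.
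Thus $T_m=1$ on $J^1_m$ and $T_m=0$ on $J^2_m$.

Define $A_m,B_m\colon[0,1]\to\R$ as follows.
The pair $(A_m,B_m)$ equals $(0,\frac13)$ on $I^0_m$, $(\frac23,-\frac13)$ on $I^1_m$, and $(\frac23,\frac13)$ on $I^2_m$.
On each $J^i_m$ it interpolates between the neighbouring values, using $s$ rescaled to that interval.
We define $H_m\colon[0,1]^2\to[0,1]$ by
\begin{equation}\label{e:rec}
H_m(x,y)=\begin{cases}
A_m(y)+B_m(y)\,H_{m+1}(x,T_my)& m\text{ even}\,,\\
A_m(x)+B_m(x)\,H_{m+1}(T_mx,y)& m\text{ odd}\,.
\end{cases}
\end{equation}
The map $H_{m+1}\mapsto H_m$ preserves the continuous functions with values in $[0,1]$, and contracts the supremum norm by a factor $3$.
So~\eqref{e:rec} has a unique solution of this kind.
For even $m$, writing $s$ for the value of the interpolating function at $y$, we have
\begin{equation}\label{e:gap}
H_m(x,y)=\begin{cases}
\frac13+\frac13(2s-1)\bigl(1-H_{m+1}(x,1)\bigr)& y\in J^1_m\,,\\[2pt]
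\frac23+\frac13(2s-1)\,H_{m+1}(x,0)& y\in J^2_m\,.
\end{cases}
\end{equation}
For odd $m$ the same formulas hold with the two variables exchanged.

\begin{lemma}\label{l:H}
The functions $H_m$ have the following properties.
\begin{enumerate}
\item $H_m$ is nondecreasing along each edge of the square, with $H_m(0,0)=0$ and $H_m(1,1)=1$.
The pair $(H_m(0,1),H_m(1,0))$ equals $(\frac34,\frac14)$ for even $m$ and $(\frac14,\frac34)$ for odd $m$.
\item $H_0\in C^{1,\alpha}([0,1]^2)$, and its normal derivative vanishes on the boundary.
\item There are $\mu_m\geq0$ with $\abs{\nabla H_m(x,y)}\leq\mu_m(x)+\mu_m(y)$ and $\int_0^1\mu_m\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{e:rec} and~\eqref{e:gap}, monotonicity along the edges and the values at $(0,0)$ and $(1,1)$ pass from $H_{m+1}$ to $H_m$.
They hold for $(x+y)/2$, and hence for the limit of the iteration.
The other corner values are the unique bounded solution of~\eqref{e:rec} evaluated at $(0,1)$ and $(1,0)$.

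Iterating~\eqref{e:rec} gives
\begin{equation}\label{e:series}
H_m=\sum_{i\geq m}(A_i\circ X_i)\prod_{m\leq l<i}(B_l\circ X_l)\,.
\end{equation}
Here $X_i$ is the coordinate $y$ (for even $i$) or $x$ (for odd $i$), to which the maps $T_l$ with $m\leq l<i$ and $l\equiv i\pmod2$ have been applied in order.
The function $X_i$ is piecewise affine.
It has at most $3^{(i-m)/2}$ nonconstant pieces, and its slopes are at most $C3^{(i-m)/2}$.
At its break points, and at $0$ and $1$, it takes the value $0$ or $1$, near which $A_i$ and $B_i$ are constant.
Therefore $A_i\circ X_i$ and $B_i\circ X_i$ are $C^{1,1}$ functions of one variable, and are constant near $0$ and $1$.

For $m=0$, their first and second derivatives are bounded by $C3^{i/2}\rho^{-i}$ and $C3^i\rho^{-2i}$.
Since $\abs{B_l}\leq\frac13$, the $i$-th term of~\eqref{e:series} has gradient at most $C3^{-i/2}\rho^{-i}$ and Hessian at most $C\rho^{-2i}$.
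By interpolation its $C^{1,\alpha}$ norm is at most $C(3^{-(1-\alpha)/2}\rho^{-1-\alpha})^i$, which is summable.
This proves the second assertion.

For the third, the gradient of the $i$-th term of~\eqref{e:series} is bounded by
\[
C3^{-(i-m)}\sum_{l=m}^i\bigl(\abs{(A_l\circ X_l)'}+\abs{(B_l\circ X_l)'}\bigr)\,.
\]
Each summand is a function of one variable with integral at most $C3^{(l-m)/2}$.
Summing over $i$ concludes the proof.
\end{proof}

We set $H=H_0$ on $Q_0=[0,1]^2$.

\subsection{Cells and channels}\label{s:geom}

The square $Q_0$, with the identity chart, is the \emph{cell} of generation $0$.
Let $Q$ be a cell of even generation $m$, with affine chart $\Psi_Q\colon Q\to[0,1]^2$.
Its three \emph{children} are the rectangles $\Psi_Q^{-1}([0,1]\times I^i_m)$.
They are cells of generation $m+1$, with chart $\Psi_Q$ followed by $(x,y)\mapsto(x,T_my)$.
The two open rectangles $\Psi_Q^{-1}((0,1)\times J^i_m)$ are \emph{channels} of generation $m$.
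For odd $m$ we exchange the two variables.

The $3^m$ cells of generation $m$ are disjoint and congruent, and their sides are comparable to $3^{-m/2}$.
Let $E$ be the set of points that lie in a cell of every generation.
Then
\[
\abs E=\prod_{m\geq0}(1-2\ep_m)>0\,,\qquad\abs{E\cap Q}=3^{-m}\abs E
\]
for each cell $Q$ of generation $m$.
Up to a null set, $Q_0$ is the disjoint union of $E$ and the channels.
The channels of generation $m$ have total area at most $\rho^m$.
(By~\eqref{e:series}, $u$ vanishes on $E$.)

On a cell $Q$ of generation $m$, the recursion~\eqref{e:rec} gives
\begin{equation}\label{e:cell}
H=\text{const}+\operatorname{sign}(\det D\Psi_Q)\,3^{-m}\,H_m\circ\Psi_Q\,.
\end{equation}
The intervals $H(Q)$ have length $3^{-m}$ and tile $[0,1]$.
Consequently $H$ pushes the normalized area on $E$ to Lebesgue measure on $[0,1]$.

The edges of $Q$ that correspond under $\Psi_Q$ to $\{x=0\}$ and $\{y=1\}$ are its \emph{inlets}, and the other two are its \emph{outlets}.
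The corners that correspond to $(0,0)$ and $(1,1)$ are its \emph{terminal corners}.
By~\eqref{e:cell} and Lemma~\ref{l:H}, the fluid enters $Q$ through the inlets, with total flux $3^{-m}$, and leaves through the outlets.
Along the two inlets $H$ runs monotonically through $H(Q)$, from one terminal corner to the other, and the same is true along the two outlets.
Each edge carries between one quarter and three quarters of the flux.

If $p$ is a point of an edge, at distance $d$ from the terminal corner $p_0$ of that edge, then
\begin{equation}\label{e:quad}
\abs{H(p)-H(p_0)}\geq cd^2\,.
\end{equation}
Indeed, consider the first descendant of $Q$ (possibly $Q$ itself) that contains $p_0$ and has an edge inside the segment $[p_0,p]$.
Its generation $l$ satisfies $3^{-l}\geq cd^2$, and that edge carries a flux of at least $3^{-l}/4$.

Two sides of a channel $S$ of $Q$ are edges of children of $Q$, and we call these its \emph{walls}.
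The other two sides, its \emph{ends}, lie in $\partial Q$.
By~\eqref{e:gap} and~\eqref{e:quad}, on $S$ we have
\begin{equation}\label{e:chan}
H=h_S+\bigl(2s(v/w)-1\bigr)\,j(d)\,,\qquad j\text{ nondecreasing}\,,\quad j(0)=0\,,\quad j(d)\geq cd^2\,.
\end{equation}
Here $h_S$ is a constant, $v\in(0,w)$ is a suitably oriented coordinate across $S$, and $d$ is the distance to one of the ends.
We call this end the \emph{tip}, and the other the \emph{root}.
The two walls are both inlets or both outlets, and we assign the same type to $S$.
In the chart of $Q$ the four cases are as follows.
\[
\begin{array}{c|cc}
 & J^1_m & J^2_m\\ \hline
m\text{ even} & \text{inlet, tip in }\{x=1\} & \text{outlet, tip in }\{x=0\}\\
m\text{ odd} & \text{outlet, tip in }\{y=1\} & \text{inlet, tip in }\{y=0\}
\end{array}
\]
In each case the root lies in an edge of $Q$ of the same type as $S$, and the tip lies in an edge of the opposite type.
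The endpoints of the tip are terminal corners of the two children adjacent to $S$.

\subsection{Extension to the plane}

On $R=(0,1)\times(1,2)$ we set
\[
H(x,y)=\bigl(1-s(y-1)\bigr)H(x,1)+s(y-1)\bigl(H(x,0)+1\bigr)\,,
\]
and we extend $H$ to the column $[0,1]\times\R$ by continuity and the rule $H(x,y+2)=H(x,y)+1$.
The functions $H(0,\cdot)$ and $H(1,\cdot)$ are then nondecreasing, and differ by at most $1$.
On $W=(1,2)\times\R$ we set
\[
H(x,y)=\bigl(1-s(x-1)\bigr)H(1,y)+s(x-1)\bigl(H(0,y)+\gamma\bigr)\,,
\]
and we extend $H$ to $\R^2$ by the rule $H(x+2,y)=H(x,y)+\gamma$.
Normal derivatives vanish on both sides of every interface.
Hence $u$ is a divergence free field in $C^\alpha(\T;\R^2)$, and its mean is $\frac12(1,-\gamma)$.

We count $R$ and $W$ as channels too, and put $h_R=1$.
In every channel $S$ we can write
\begin{equation}\label{e:chan2}
H=\bigl(1-s(v/w)\bigr)h_0(z)+s(v/w)\,h_1(z)\,,
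\end{equation}
where $z$ is a coordinate along $S$, $v\in(0,w)$ is a coordinate across it, and $h_0<h_1$ are monotone.
We orient $z$ so that $u\cdot\nabla z=\partial_vH>0$.
The difference $h_1-h_0$ equals $2j$ for channels in $Q_0$.
It is at least $c$ in $R$ by~\eqref{e:quad}, and at least $\gamma-1$ in $W$.
Since $w\leq1$ and $s'(t)\geq3\min\{t,1-t\}$, it follows that for all $\delta\in(0,1)$,
\begin{equation}\label{e:speed}
\partial_vH\geq c\delta^3\qquad\text{on }S_\delta:=\{p\in S:\dist(p,\partial S)\geq\delta\}\,.
\end{equation}

\section{Cells of Diffusive Size (Proof of Lemma~\ref{l:trap})}\label{s:cells}

Given $\ka\leq1$, fix the integer $n\geq0$ for which
\[
3^{-n}\leq\ka<3^{1-n}\,.
\]
A cell of generation $n$ has area comparable to $\ka$, and the oscillation of $H$ on it is at most $\ka$.
Writing the drift in divergence form, as is standard for cellular flows~\cite{FP94}, we can thus treat it on the same footing as the diffusion.

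\begin{proof}[Proof of Lemma~\ref{l:trap}]
For each cell $Q$ of generation $n$, choose a smooth $\varphi_Q\geq0$ supported in the interior of $Q$, with $\int\varphi_Q=1$ and
$\norm{\varphi_Q}_{L^\infty}+\norm{\nabla\varphi_Q}_{L^2}\leq C/\ka$.
Let $\theta_Q(t)=\int\theta(t)\varphi_Q$, and let $h$ be any value of $H$ on $Q$.
Integration by parts gives
\[
\frac{d\theta_Q}{dt}=-\ka\int\nabla\theta\cdot\nabla\varphi_Q+\int(H-h)\,(\partial_x\theta\,\partial_y\varphi_Q-\partial_y\theta\,\partial_x\varphi_Q)\,,
\]
so $\abs{d\theta_Q/dt}\leq C\norm{\nabla\theta}_{L^2(Q)}$.
By the Poincar\'e inequality, $\norm{\theta-\theta_Q}_{L^2(Q)}^2\leq C\ka\norm{\nabla\theta}_{L^2(Q)}^2$.
Summing over cells, we see that $\bar\theta=\sum_Q\theta_Q\mathbf 1_Q$ satisfies
\[
\norm{\theta-\bar\theta}_{L^2(E)}^2+\norm{\partial_t\bar\theta}_{L^2(E)}^2\leq C\ka\norm{\nabla\theta}_{L^2}^2\,.
\]
By~\eqref{e:energy}, both $\theta-\bar\theta$ and $\partial_t\bar\theta$ have norm at most $C\norm{\theta_0}_{L^2}$ in $L^2((0,\infty)\times E)$.
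The lemma now follows from Minkowski's inequality.
\end{proof}

Next we construct a cutoff function that separates the inlet channels from the outlet channels.
Its derivative along the flow approximates a multiple of $\mathbf 1_E$, and this is what connects $E$ to the rest of the torus.

\begin{lemma}\label{l:cutoff}
Let $Q$ be a cell of generation at most $n$, and let $k\geq1$.
There is a Lipschitz function $\zeta\colon Q\to[0,1]$ with $\sqrt\ka\,\abs{\nabla\zeta}\leq C3^{k/2}$ and the following properties.
\begin{enumerate}
\item We have $\zeta=1$ on the inlets of $Q$ and $\zeta=0$ on the outlets, except possibly at points where $H$ is within $\ka$ of an endpoint of $H(Q)$.
\item For every Lipschitz function $g$ on $Q$,
\begin{equation}\label{e:sink}
\Bigl|\int_Qg\,u\cdot\nabla\zeta+\frac1{\abs E}\int_{E\cap Q}g\Bigr|
\leq C3^{-k}\norm g_{L^\infty}+C3^{k/2}\sqrt\ka\,\norm{\nabla g}_{L^1(Q)}\,.
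\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be the shorter side of a cell of generation $n+k$, so that $r\geq c3^{-k/2}\sqrt\ka$.
Call $1$ the \emph{nominal value} of an inlet, and $0$ that of an outlet.

\step1{Definition of $\zeta$}
On the inlets of $Q$ put $\zeta=1$.
On each outlet put $\zeta=1-\min\{1,d/r\}$, where $d$ is the distance to the terminal corner of that edge.
On the closure of a channel in $Q$ of generation less than $n$, with $d$ the distance to its tip, put
\[
\zeta=\begin{cases}\min\{1,d/r\}&\text{for an inlet channel}\,,\\ 1-\min\{1,d/r\}&\text{for an outlet channel}\,.\end{cases}
\]

We claim that these definitions are consistent, and that on the boundary of each cell $Q'\subseteq Q$ of generation at most $n$, the function $\zeta$ takes its nominal values except within distance $r$ of the terminal corners.
This holds for $Q$.
Suppose it holds for a cell $Q'$ of generation less than $n$.
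The ends of the channels of $Q'$ are at distance at least $r$ from the corners of $Q'$, so $\zeta$ has already been given its nominal value there.
This agrees with the new definition, because a root lies in an edge of the same type as its channel, and a tip in an edge of the opposite type.
On the walls, $\zeta$ is nominal except within distance $r$ of the tip, whose endpoints are terminal corners of the children.
The terminal corners of $Q'$ are also terminal corners of children.
This proves the claim.

On the boundary of each cell of generation $n$, the function $\zeta$ is now $C/r$-Lipschitz.
We extend it to the interior with the same bound and with values in $[0,1]$.
This gives the gradient estimate.
The points of an edge within distance $r$ of a terminal corner lie in one cell of generation $n+k$, on which $H$ varies by $3^{-n-k}$.
This gives the first property.

\step2{The channels}
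In a channel $S$ of generation less than $n$, the function $\zeta$ depends only on $d$.
By~\eqref{e:chan},
\[
\int_S\abs{u\cdot\nabla\zeta}=\frac1r\int_0^r2j(t)\,dt\leq2j(r)\leq2\cdot3^{-n-k}\,.
\]
There are fewer than $3^n$ such channels.
Together they contribute at most $2\cdot3^{-k}\norm g_{L^\infty}$ to the first integral in~\eqref{e:sink}.

\step3{The cells}
Let $Q'\subseteq Q$ be a cell of generation $n$, and let $g_{Q'}$ be the average of $g$ over $Q'$.
The flux through the part of $\partial Q'$ where $\zeta$ is not nominal is at most $4\cdot3^{-n-k}$.
So, by the divergence theorem,
\begin{equation}\label{e:c1}
\int_{Q'}u\cdot\nabla\zeta=-3^{-n}+O(3^{-n-k})\,.
\end{equation}
By Lemma~\ref{l:H} and~\eqref{e:cell}, on $Q'$ we have $\abs u\leq\mu'(x)+\mu''(y)$, where $\mu'$ and $\mu''$ have integral at most $C3^{-n}$.
By the trace and Poincar\'e inequalities in $W^{1,1}$, the integral of $\abs{g-g_{Q'}}$ over any horizontal or vertical segment in $Q'$ is at most $C\norm{\nabla g}_{L^1(Q')}$.
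Hence
\begin{equation}\label{e:c2}
\int_{Q'}\abs{g-g_{Q'}}\,\abs{u\cdot\nabla\zeta}\leq\frac{C3^{-n}}r\norm{\nabla g}_{L^1(Q')}\leq C3^{k/2}\sqrt\ka\,\norm{\nabla g}_{L^1(Q')}\,.
\end{equation}
Finally, since $\abs{E\cap Q'}=3^{-n}\abs E$,
\begin{equation}\label{e:c3}
\Bigl|3^{-n}g_{Q'}-\frac1{\abs E}\int_{E\cap Q'}g\Bigr|\leq C\int_{Q'}\abs{g-g_{Q'}}\leq C\sqrt\ka\,\norm{\nabla g}_{L^1(Q')}\,.
\end{equation}
Summing~\eqref{e:c1}--\eqref{e:c3} over the at most $3^n$ cells $Q'$ and using Step~2, we obtain~\eqref{e:sink}.
\end{proof}

\section{Nearly Steady States (Proof of Lemma~\ref{l:steady})}\label{s:steady}

Let $f$ satisfy~\eqref{e:almost} with $\ka\leq\eta$, and regard it as a periodic function on $\R^2$.
We may assume $\eta$ is small, since the conclusion always holds with $\lambda=8$.
Testing $\ka\Delta f\pm u\cdot\nabla f$ against $f$ shows $\ka\norm{\nabla f}_{L^2}^2\leq\eta$.
Testing it against a Lipschitz function $\psi$ on $\R^2$, whose support has diameter at most $C$, then gives
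\begin{equation}\label{e:test}
\Bigl|\int_{\R^2}f\,u\cdot\nabla\psi\Bigr|\leq C\eta\norm\psi_{L^\infty}+C\sqrt{\eta\ka}\,\norm{\nabla\psi}_{L^\infty}\,.
\end{equation}

Since $H$ pushes the normalized area on $E$ to Lebesgue measure, there is a function $F\colon[0,1]\to[-1,1]$ such that
\[
\int_0^1F\chi\,dh=\frac1{\abs E}\int_Ef\,\chi(H)\qquad\text{for all bounded }\chi\,.
\]
We extend $F$ to $\R$ with period $1$, and note that its mean is $f_E$.
We will show that $F$ is weakly close to $f_E$, and that it determines $f$ in the channels.

\subsection{Test functions on cells and columns}

Let $Q$ be a cell, and let $\chi$ be a Lipschitz function supported in $H(Q)$, at distance at least $\eta$ from its endpoints.
If $\chi\neq0$, the generation of $Q$ is at most $n$.
Apply Lemma~\ref{l:cutoff} with $3^k$ comparable to $\eta^{-1/3}$, and define functions on $Q$ by
\[
\chi^\inl_Q=\chi(H)\,\zeta\,,\qquad\chi^\out_Q=\chi(H)\,(1-\zeta)\,.
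\]
Then $\chi^\inl_Q$ equals $\chi(H)$ on the inlets and vanishes on the outlets, and the reverse is true of $\chi^\out_Q$.
The gradients of both are bounded by $C\ka^{-1/2}\eta^{-1/6}\norm\chi_\Lip$.
We use~\eqref{e:sink} with $g=f\chi(H)$, for which $\sqrt\ka\,\norm{\nabla g}_{L^1}\leq C\sqrt\eta\,\norm\chi_\Lip$.
Since $u\cdot\nabla\chi(H)=0$, this gives
\begin{equation}\label{e:drain}
\int_Qf\,u\cdot\nabla\chi^\out_Q=-\int_Qf\,u\cdot\nabla\chi^\inl_Q=\int F\chi\,dh+O\bigl(\eta^{1/3}\norm\chi_\Lip\bigr)\,.
\end{equation}

When $Q=Q_0$ we extend these functions to the column $[0,1]\times\R$.
We extend $\chi^\inl_{Q_0}$ by $\chi(H)$ on the closure of $R$, and $\chi^\out_{Q_0}$ by $\chi(H)$ on the closure of $R-(0,2)$.
Elsewhere in the column both are zero.
Note that $H\geq1$ on the top and right sides of $R$, and $H\leq0$ on the bottom and left sides of $R-(0,2)$.
The extensions $\chi^\inl$ and $\chi^\out$ are therefore Lipschitz, and
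\begin{equation}\label{e:column}
(\chi^\inl,\chi^\out)=\begin{cases}(\chi(H),0)&\text{on }\{x=0\}\,,\\(0,\chi(H))&\text{on }\{x=1\}\,.\end{cases}
\end{equation}
They satisfy~\eqref{e:drain} with the integrals taken over the column.
By periodicity, the same constructions apply to the translate $Q_0+(2i,2l)$ and its column, where $i,l\in\Z$.
There $H$ takes values in $[0,1]+i\gamma+l$, and $F$ is replaced by $F(\cdot-i\gamma)$.

Every test function used below is glued together from functions of this kind, and from functions whose Lipschitz norm is bounded independently of $\ka$.
If $K$ bounds the latter norms and the norms $\norm\chi_\Lip$ involved, the right side of~\eqref{e:test} is at most $CK\eta^{1/3}$.

\subsection{The effect of the mean flow}

\begin{lemma}\label{l:rot}
For every interval $I$ we have $\bigl|\int_I(F-f_E)\,dh\bigr|\leq\omega(\eta)$, where
\[
\omega(\eta)=C\inf_{N\geq1}\Bigl(\eta^{1/6}\sum_{q=1}^N\frac1{\abs{e^{2\pi iq\gamma}-1}}+N^{-1/2}\Bigr)\,.
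\]
\end{lemma}
\begin{proof}
The point of $\gamma+\Z$ in $(0,1)$ divides $(0,1)$ into two intervals.
Let $\chi$ be Lipschitz and supported in one of them, at distance at least $\eta$ from its endpoints.
Define $\psi$ to be $\chi^\out$ on $[0,1]\times\R$, $\chi(H)$ on $W$, the appropriate translated version of $\chi^\inl$ on $[2,3]\times\R$, and zero elsewhere.
By~\eqref{e:column}, $\psi$ is Lipschitz, and it has bounded support.
Now~\eqref{e:test} and~\eqref{e:drain} give
\[
\Bigl|\int\bigl(F(h)-F(h-\gamma)\bigr)\chi(h)\,dh\Bigr|\leq C\eta^{1/3}\norm\chi_\Lip\,.
\]
We apply this on both intervals to $e^{-2\pi iqh}$, cut off at distance comparable to $\eta^{1/6}$ from the endpoints.
For the Fourier coefficients of $F$ we obtain
\[
\abs{e^{2\pi iq\gamma}-1}\,\abs{\hat F(q)}\leq C\abs q\,\eta^{1/6}\,,\qquad q\neq0\,.
\]
The integral in the statement is at most $\sum_{q\neq0}\abs{\hat F(q)}/\abs q$.
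We use the last bound for $\abs q\leq N$, and the Cauchy--Schwarz and Parseval inequalities for $\abs q>N$.
\end{proof}

Since $\gamma$ is irrational, $\omega(\eta)\to0$ as $\eta\to0$.
If $b$ is Diophantine, the sum over $q$ grows at most like a power of $N$, and so $\omega(\eta)\leq C\eta^c$.

\subsection{The solution in a channel}

For a channel $S$ in $Q_0$, and for $S=R$, let $D_S=S$ and $Z_S=\{h_S\}$.
For $W$, let $D_W=W\cap\{\gamma<H<\gamma+1\}$ and $Z_W=\{\gamma,\gamma+1\}$.
Up to a null set, $E$ and the sets $D_S$ partition a fundamental domain of $\T$.

\begin{lemma}\label{l:chan}
Let $\delta$ be small, with $\delta^7\geq\eta$.
If $\varphi$ is a Lipschitz function supported in $D_S\cap S_\delta\cap\{\dist(H,Z_S)\geq\delta^7\}$, then
\[
\Bigl|\int(f-f_E)\,\varphi\Bigr|\leq C\delta^{-11}\bigl(\eta^{1/3}+\omega(\eta)\bigr)\norm\varphi_\Lip\,.
\]
\end{lemma}
\begin{proof}
We normalize $\norm\varphi_\Lip=1$.
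If $S\neq W$, we may split $\varphi$ in two and assume that it is supported on one side of $\{H=h_S\}$.

\step1{Integration along stream lines}
By~\eqref{e:chan2}, the pair $(z,h)=(z,H)$ is a $C^1$ system of coordinates on $S$.
The stream line $\{H=h\}$ corresponds to the interval $I_h=\{z:h_0(z)<h<h_1(z)\}$.
Let $\Phi(z,h)$ be the function $\varphi/\partial_vH$ written in these coordinates, and extended by zero to $\R^2$.
On the support of $\varphi$, the bound~\eqref{e:speed} shows that the inverse coordinate map has derivative at most $C\delta^{-3}$.
Also $\abs{\nabla\partial_vH}\leq Cw^{-2}\leq C\delta^{-2}$ there.
Hence $\norm\Phi_\Lip\leq C\delta^{-11}$.
Define
\[
\chi(h)=\int_\R\Phi(z',h)\,dz'\,,\qquad\psi=\int_{-\infty}^z\Phi(z',H)\,dz'\quad\text{on }\overline S\,.
\]
Both have Lipschitz norm at most $C\delta^{-11}$.
Moreover $\int\chi=\int\varphi$, and $u\cdot\nabla\psi=\varphi$ in $S$.
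At a point of $\partial S$, we have $\psi=0$ if $z$ precedes $I_H$, and $\psi=\chi(H)$ if $z$ follows $I_H$.
(If $I_H$ is empty, both values are zero.)

\step2{Extension across a wall}
Suppose first that $S$ is an inlet channel in $Q_0$.
Then $z$ increases from the root to the tip, and by~\eqref{e:chan} every nonempty $I_h$ begins at the root.
So $\psi=0$ on the root, and $\psi=\chi(H)$ on the walls and the tip.
The support of $\chi$ lies in the interior of the range of $H$ on one of the walls.
Let $Q$ be the cell that has this wall as an inlet.
Then $\chi(H)$ vanishes on the tip, on the other wall, and on the other inlet of $Q$.

One endpoint of $H(Q)$ is $h_S$, which is at distance at least $\delta^7\geq\eta$ from the support of $\chi$.
The other is at distance at least $\abs{H(Q)}/4\geq cw^2\geq c\delta^2\geq\eta$.
We may therefore extend $\psi$ by $\chi^\inl_Q$ on $Q$ and by zero elsewhere, and the result is Lipschitz.
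By~\eqref{e:test} and~\eqref{e:drain},
\begin{equation}\label{e:fF}
\int f\varphi=\int F\chi\,dh+O\bigl(\delta^{-11}\eta^{1/3}\bigr)\,.
\end{equation}

If $S$ is an outlet channel in $Q_0$, every nonempty $I_h$ ends at the root.
We then use $\psi-\chi(H)$ on $S$ and $-\chi^\out_Q$ on $Q$, and obtain~\eqref{e:fF} again.

If $S=R$, then $z=x$, and a nonempty $I_h$ begins at $x=0$ when $h<1$ and ends at $x=1$ when $h>1$.
So the first argument applies to $\varphi$ supported in $\{H<1\}$, with $Q=Q_0$.
The second applies to $\varphi$ supported in $\{H>1\}$, with $Q=Q_0+(0,2)$.

Finally, if $S=W$, then $z=-y$.
Since $H(0,\cdot)$ and $H(1,\cdot)$ are nondecreasing, $\psi=0$ on $\{x=1\}$ and $\psi=\chi(H)$ on $\{x=2\}$.
We extend $\psi$ to $[2,3]\times\R$ by the translated version of $\chi^\inl$, and by zero elsewhere.
This gives~\eqref{e:fF} with $F(\cdot-\gamma)$ in place of $F$.

\step3{Conclusion}
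The support of $\chi$ has diameter at most $1$.
Integrating by parts and using Lemma~\ref{l:rot}, we get
$\bigl|\int(F-f_E)\chi\bigr|\leq C\delta^{-11}\omega(\eta)$, and the same bound holds for $F(\cdot-\gamma)$.
Since $\int\chi=\int\varphi$, the lemma follows from~\eqref{e:fF}.
\end{proof}

It remains to add up the contributions of the channels and of $E$.

\begin{proof}[Proof of Lemma~\ref{l:steady}]
Let $\norm\varphi_\Lip\leq1$, and choose
\[
\delta=\bigl(\eta^{1/3}+\omega(\eta)\bigr)^{1/21}\,.
\]
Then $\delta^7\geq\eta$, and $\delta$ is small when $\eta$ is.
Fix a Lipschitz function $\vartheta\colon[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.
For each channel $S$, set
\[
\varphi_S=\mathbf 1_{D_S}\,\varphi\;\vartheta\Bigl(\frac{\dist(\cdot,\partial S)}\delta\Bigr)\,\vartheta\Bigl(\frac{\dist(H,Z_S)}{\delta^7}\Bigr)\,.
\]
We have $\norm{\varphi_S}_\Lip\leq C\delta^{-7}$.
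The set $S_\delta$ is nonempty only if $S$ contains a disc of radius $\delta$, and this happens for at most $C\delta^{-2}$ channels.
Lemma~\ref{l:chan} therefore gives
\begin{equation}\label{e:s1}
\sum_S\Bigl|\int(f-f_E)\,\varphi_S\Bigr|\leq C\delta^{-20}\bigl(\eta^{1/3}+\omega(\eta)\bigr)=C\delta\,.
\end{equation}

Next we bound the area on which the cutoffs act.
The sets $D_S\setminus S_{2\delta}$ have total area at most
\[
C\delta+C\sum_{m\geq0}\min\{\rho^m,\,3^{m/2}\delta\}\leq C\delta^c\,.
\]
By~\eqref{e:speed}, the subset of $S_\delta$ where $\dist(H,Z_S)\leq2\delta^7$ has area at most $C\delta^4$.
These subsets have total area at most $C\delta^2$.
Thus
\begin{equation}\label{e:s2}
\sum_S\int_{D_S}\abs{\varphi-\varphi_S}\leq C\delta^c\,.
\end{equation}

Finally, choose $m$ with $3^{-m}$ comparable to $\delta^2$.
On each cell $Q$ of generation $m$, the function $\varphi$ is within $C\delta$ of a constant of size at most $1$.
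By the definition of $F$ and Lemma~\ref{l:rot},
\[
\Bigl|\int_{E\cap Q}(f-f_E)\Bigr|=\abs E\,\Bigl|\int_{H(Q)}(F-f_E)\,dh\Bigr|\leq\omega(\eta)\,.
\]
Summing over these cells, we find
\begin{equation}\label{e:s3}
\Bigl|\int_E(f-f_E)\,\varphi\Bigr|\leq C\delta+C\delta^{-2}\omega(\eta)\leq C\delta\,.
\end{equation}
Together, \eqref{e:s1}--\eqref{e:s3} prove the lemma with $\lambda(\eta)=C\bigl(\eta^{1/3}+\omega(\eta)\bigr)^{c}$.
This tends to zero with $\eta$, and is bounded by a power of $\eta$ when $b$ is Diophantine.
\end{proof}

\end{document}
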